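\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Clique}{\textsf{Clique}}
\newcommand{\Biclique}{\textsf{Biclique}}
\newcommand{\SetInt}{\textsf{SetIntersection}}
\newcommand{\XOR}{\textsf{XOR}}
\newcommand{\ETH}{\textsf{ETH}}
\newcommand{\SETH}{\textsf{SETH}}
\newcommand{\Wone}{\textsf{W[1]}}

\title{Doubly Panchromatic Graphs and the Hardness of Finding Bicliques}
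\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bukh, Karthik and Narayanan constructed panchromatic graphs in order to remove
the colours from hard instances of the parameterized set intersection problem.
We give polynomial-time randomized constructions of two variants with much
stronger soundness.
\begin{itemize}
\item Doubly Panchromatic Graphs: both sides carry $k$ colours, every choice of
labels for the colours is realized by a copy of $K_{k,k}$, and no copy of
$K_{\varepsilon k,\varepsilon k}$ repeats a colour on either side.
\item Panchromatic Graphs with Polynomial Gap: repeating a colour costs a
factor $n^{\Omega(1/k)}$ in the number of common neighbours, rather than a constant.
\end{itemize}
These graphs yield the following unconditional randomized reductions.
\begin{itemize}
\item $k$-\Clique{} reduces to $k$-\Biclique{} with the same $k$. The best
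previous reduction, due to Lin, squares the parameter.
\item $k$-\Biclique{} is \Wone-hard to approximate within any constant factor.
\item $k$-\XOR{} reduces to approximating $O(k)$-\SetInt{} within a factor
$n^{\Omega(1/k)}$. This raises the factor $F(k)$ in the \ETH{} lower bound of
Bukh, Karthik and Narayanan to a power of $n$, and bases that bound on a weaker
assumption.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

Several lower bounds in parameterized complexity have an extremal graph at their
core. Two basic problems about a bipartite graph on $n$ vertices illustrate
this. In $k$-\SetInt{} one looks for $k$ left vertices with as many common
neighbours as possible, and in $k$-\Biclique{} one looks for a copy of
$K_{k,k}$. Exhaustive search solves both in time $n^{k+O(1)}$. Each has a
coloured version, in which a solution must take one vertex from every colour
class, and these versions are easily shown to be hard. The difficulty is to get
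rid of the colours.

Lin~\cite{Lin18} was the first to overcome this difficulty. He proved that
$k$-\Biclique{} is \Wone-hard, and that $k$-\SetInt{} is \Wone-hard to
approximate within $n^{\Omega(1/\sqrt k)}$. His reductions from $k$-\Clique{}
at least square the parameter, so they rule out only $n^{o(\sqrt k)}$ time under
the Exponential Time Hypothesis (\ETH). He asked whether there is a reduction
from \Clique{} to \Biclique{} that is linear in the parameter.

Bukh, Karthik and Narayanan~\cite{BKN} then used random polynomials to build
\emph{panchromatic graphs}. In such a graph one side has $k$ colours, a constant
fraction of the $k$-sets that use all colours have $t$ common neighbours, and
every other $k$-set has at most $t/\lambda$. Here $\lambda$ is any constant and
$t=(\lambda(k^2+2))^k$. They deduced that, under \ETH, no $n^{o(k)}$-time
algorithm approximates $k$-\SetInt{} within any factor $F(k)$, and they proved a
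sharper time bound under \SETH. They left two related questions open: a tight
time bound for $k$-\Biclique, and a tight time bound for approximating
$k$-\SetInt{} within a power of $n$.

The setting has since changed. Two preprints of October 2026 give
$2^{o(n)}$-time algorithms for 3-\textsf{SAT}~\cite{Ope26,Ant26};
see~\cite{MIT26} for a discussion. If they are correct, then every lower bound
that assumes \ETH, \SETH{} or Gap-\ETH{} is vacuous. This includes the
inapproximability of $k$-\Biclique{} proved in~\cite{CCK}. The assumptions that
$\Wone\ne\textsf{FPT}$ and that $k$-\Clique{} needs time $n^{\Omega(k)}$ are
not affected, and strong inapproximability of $k$-\Clique{} has been derived
from each of them~\cite{Lin21,CLZ26,Note26}.

We know of no such result for $k$-\Biclique. Its approximation was not known to
be hard even under the Parameterized Inapproximability Hypothesis~\cite{FKLM},
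and the remaining evidence comes from an average-case assumption about planted
cliques~\cite{MRS}. In view of all this, we state our results as unconditional
constructions and reductions.

\subsection{Our Contributions}
We describe the graphs first and their applications second.

\subsubsection{Constructions of Panchromatic Graphs}
Each vertex of our graphs has a \emph{colour} in $[k]$ and a \emph{label} in
$[n]$. A set is \emph{rainbow} if its vertices have distinct colours. A rainbow
$k$-set \emph{spells} the word in $[n]^k$ formed by its labels. Our main theorem
controls the colours on both sides of a biclique at once.

\begin{theorem}[Informal version of Theorem~\ref{thm:double}]\label{thm:idouble}
For every $\varepsilon>0$ there is a $C$ such that, for all $k$ and $n$, one can
sample in time $O_k(n^C)$ a bipartite graph with the following properties.
\begin{description}
\item[Completeness] Any two words in $[n]^k$ are spelled by the two sides of
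some $K_{k,k}$.
\item[Soundness] Both sides of every $K_{r,r}$ with $r\ge\varepsilon k$ are rainbow.
\end{description}
\end{theorem}

In particular, the left side is panchromatic with $t=k$ common neighbours
against fewer than $\varepsilon k$, whereas $t$ exceeds $k^{2k}$ in~\cite{BKN}.
The exponent $C$ is $O(\varepsilon^{-1}\log^6(2/\varepsilon))$, which is optimal
up to the logarithms. If only one side is coloured, the same ingredients give a
polynomial gap.

\begin{theorem}[Informal version of Theorem~\ref{thm:single}]\label{thm:isingle}
For a set of values of $k$ with bounded consecutive ratios, one can sample in
time $O_k(n^{O(1)})$ a bipartite graph in which every word is spelled by a left
$k$-set with at least $n/2$ common neighbours, and every left $k$-set missing
$j$ colours has at most $2n^{1-j/(6k)}$ common neighbours.
\end{theorem}

Our completeness is a relaxation of that in~\cite{BKN}. We ask that every word
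be spelled by some good $k$-set, and not that a constant fraction of all rainbow
$k$-sets be good. This is all that composition with a coloured instance needs.

\subsubsection{Applications to Biclique and Set Intersection}
The first application answers Lin's question, for randomized reductions. It also
gives the tight time bound for $k$-\Biclique{} sought in~\cite{BKN}.

\begin{theorem}[Informal version of Theorem~\ref{thm:exact}]
There is a randomized $O_k(n^{O(1)})$-time reduction from $k$-\Clique{} to
$k$-\Biclique{} that does not change $k$. Hence one of these problems has a
randomized $n^{o(k)}$-time algorithm if and only if the other does.
\end{theorem}

Since the soundness in Theorem~\ref{thm:idouble} applies to small bicliques as
well, gaps survive the reduction.

\begin{theorem}[Informal version of Corollary~\ref{cor:approx}]
Approximating $k$-\Biclique{} within any constant factor is \Wone-hard under
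randomized reductions. If $k$-\Clique{} needs randomized time $n^{\Omega(k)}$,
then no $O_k(n^{O(1)})$-time algorithm achieves the factor $k^{1/6}$.
\end{theorem}

The last application strengthens the \ETH{} theorem of~\cite{BKN} in both its
hypothesis and its conclusion.

\begin{theorem}[Informal version of Theorem~\ref{thm:xor}]
If $k$-\XOR{} has no randomized $n^{o(k)}$-time algorithm, then no randomized
$n^{o(k)}$-time algorithm approximates $k$-\SetInt{} within $n^{c/k}$, where
$c>0$ is an absolute constant.
\end{theorem}

The hypothesis here is implied by randomized \ETH, and we do not know it to
fail. All our reductions lose a constant factor in the exponent of $n$, so we
obtain no analogue of the $n^{k-\varepsilon}$ bound that~\cite{BKN} derives from
\SETH.

\subsubsection{Bigger Picture: Counting Bicliques}
Theorem~\ref{thm:idouble} also bears on a generalized Tur\'an problem. For
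$r\le k$, an $N$-vertex graph without $K_{r,k+1}$ has $O_k(N^r)$ copies of
$K_{k,k}$. This is attained for $r=2$~\cite{PTY}; see~\cite{JLY} for related
results with $r=3$. Our graphs contain no $K_{r,k+1}$ and have
$N^{\Omega(r/\log^6(2k/r))}$ copies of $K_{k,k}$. So the exponent has order $k$
whenever $r/k$ is bounded below.

\subsection{Our Techniques}
Independent random edges cannot give Theorem~\ref{thm:idouble}. If they are
sparse enough to exclude a large biclique between two colour classes, then they
exclude the rainbow ones too. We therefore correlate the edges.

A colour is a hyperplane in $\Z_\Delta^h$, in one of $m$ directions. A vertex is
the restriction of a low-degree polynomial to the integer points of a
cross-polytope that reduce into this hyperplane modulo $\Delta$. Restricting
further to single residue classes breaks the vertex into \emph{atoms}. We toss a
biased coin for every pair of atoms, and join two vertices if they are
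consistent and all the coins between their atoms succeed. The analysis has three
parts.
\begin{enumerate}
\item The restrictions of one polynomial share each atom $m$ times on each side.
So they form a biclique as soon as a relatively small number of coins succeed.
\item If one side of a biclique has many colours, then consistency forces the
other side to be rainbow.
\item If both sides have few colours, then few atoms are shared. The biclique
needs about $m^2$ times as many coins per edge as in (1), and a union bound
excludes it.
\end{enumerate}
The union bound in (3) costs a factor $m\cdot\mathrm{poly}(h)$ in the exponent.
The cross-polytope lets us take $m$ exponential in $h$, so the gain $m^2$ wins.

The main work in (3) is to show that vertices of one colour share few atoms.
Grouping evaluation points is the idea behind folded codes~\cite{GR}, and
Lemma~\ref{lem:design} adapts the Wronskian argument of Guruswami and
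Kopparty~\cite{GK}. Lemma~\ref{lem:entropy} is a case of the discrete
Brascamp--Lieb inequality~\cite{CDKSY}, which Brakensiek, Chen, Dhar and
Zhang~\cite{BCDZ} applied to list recovery. It loses a factor $\log k$. We avoid
this loss by passing to a random subspace-evasive subset, as in~\cite{Gur}, and
proving a growth estimate (Theorem~\ref{thm:growth}) whose random sampling of
positions is in the spirit of~\cite{KRSW}. Turning a small union into a large
common neighbourhood is Lin's idea~\cite{Lin18}, and restrictions of polynomials
were used for bicliques by Khot~\cite{Khot}.

\subsection{Organization of Paper}
Section~\ref{sec:prelim} collects definitions and quoted results, and
Section~\ref{sec:defs} states the two constructions precisely.
Section~\ref{sec:tools} develops the algebraic tools, which are used in
Section~\ref{sec:cons} to build the graphs. The reductions are in
Section~\ref{sec:lower}, and Section~\ref{sec:open} lists open problems.

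\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Logarithms are to base $2$, and $O_k(\cdot)$ hides a factor computable from $k$.
The \emph{rank} $\rk S$ of a nonempty set of vectors is one more than the
dimension of its affine hull. Randomized algorithms and reductions have bounded
two-sided error.

\subsection{Problems and Hypotheses}
The problems $k$-\Clique, $k$-\Biclique{} and $k$-\SetInt{} are as above. In
\emph{gap $\ell$-\Clique} one must distinguish graphs with an $\ell$-clique from
graphs with no clique on more than $\ell/3$ vertices. In $k$-\XOR{} one is given
$k$ lists of $n$ vectors in $\F_2^L$, with $L=O_k(\log n)$, and must decide
whether some choice of one vector per list sums to zero.

\begin{hypothesis}[Clique Hypothesis]\label{hyp}
There is a $\gamma>0$ such that, for all large $k$, no randomized algorithm
decides $k$-\Clique{} in time $O(n^{\gamma k})$.
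\end{hypothesis}

We quote two hardness results. They are used only in
Corollary~\ref{cor:approx}, and the second is from a recent preprint.

\begin{theorem}[\cite{Lin21}]\label{thm:lin}
Gap $\ell$-\Clique, parameterized by $\ell$, is \Wone-hard.
\end{theorem}

\begin{theorem}[{\cite[Lemma 2 and Section 4]{Note26}}]\label{thm:note}
For each integer $b\ge2$ there are an $M\ge b$ and a reduction from
$M$-\Clique{} to gap $3(b^4+1)$-\Clique{} that runs in time $O_b(n^{O(M/b)})$,
with an absolute constant in the exponent.
\end{theorem}

\subsection{Two Standard Inequalities}

\begin{lemma}[Schwartz--Zippel with multiplicities~\cite{DKSS}]\label{lem:sz}
Let $\Phi$ be a nonzero polynomial in $g$ variables over a field, and let $I$ be
a finite nonempty subset of the field. The average multiplicity with which
$\Phi$ vanishes at a point of $I^g$ is at most $\deg\Phi/|I|$.
\end{lemma}

\begin{lemma}[Janson's inequality~{\cite[Theorem 2.14]{JLR}}]\label{lem:janson}
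Fix finitely many independent basic events, and let each event $I_f$ of a finite
family be an intersection of basic events. Put $\mu=\sum_f\pr(I_f)$. Let
$\sigma$ be the sum of $\pr(I_f\cap I_g)$ over the ordered pairs $(f,g)$,
including $f=g$, that share a basic event. Then no $I_f$ occurs with probability
at most $\exp(-\mu^2/(2\sigma))$.
\end{lemma}

\section{Doubly Panchromatic Graphs: Definitions and Results}\label{sec:defs}

Suppose that each vertex has a colour in $[k]$ and a label in $[n]$. A set
\emph{spells} $x\in[n]^k$ if it has exactly one vertex of each colour $i$, and
that vertex has label $x_i$. A \emph{biclique} in a bipartite graph $G(A,B)$ is
a pair $S\subset A$, $S'\subset B$ with all edges between $S$ and $S'$ present.

\begin{definition}[$(n,k,r)$-doubly panchromatic graph]
This is a bipartite graph $G(A,B)$, coloured and labelled as above on both
sides, with the following properties.
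\begin{description}
\item[Completeness] For all $x,y\in[n]^k$ there is a biclique $(S,S')$ such that
$S$ spells $x$ and $S'$ spells $y$.
\item[Soundness] In every biclique $(S,S')$ with $|S|,|S'|\ge r$, both $S$ and
$S'$ are rainbow.
\end{description}
\end{definition}

\begin{theorem}\label{thm:double}
There is a randomized algorithm that, given $n\ge2$ and $1\le r\le k$, outputs
an $(n,k,r)$-doubly panchromatic graph with probability at least $0.99$. With
$\lambda=k/r$, it runs in time $O_k(n^{C\lambda\log^6(2\lambda)})$ for an
absolute constant $C$.
\end{theorem}

The exponent has to grow at least linearly with $\lambda$.

\begin{proposition}
Every $(n,k,r)$-doubly panchromatic graph has $|A|\ge n^{2k/r}$.
\end{proposition}
\begin{proof}
Suppose that two copies $(S_1,S_1')$ and $(S_2,S_2')$ of $K_{k,k}$ share $r$
left vertices. By soundness $S_1'\cup S_2'$ is rainbow, so $S_1'=S_2'$. In the
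same way $S_1=S_2$. So there are at most $|A|^r$ copies of $K_{k,k}$, while
completeness supplies $n^{2k}$.
\end{proof}

\begin{theorem}\label{thm:single}
There are absolute constants $m_0$ and $C$ with the following property. Let
$k=m_0\Delta$ for an odd prime $\Delta$, and let $n\ge n_0(k)$, where $n_0$ is
computable. In time $O_k(n^C)$ one can sample a bipartite graph $G(A,B)$, with
$A$ coloured and labelled and $|B|=n^2$, such that the following hold with
probability at least $0.99$.
\begin{description}
\item[Completeness] Every $x\in[n]^k$ is spelled by a subset of $A$ with at
least $n/2$ common neighbours.
\item[Soundness] For every $j\ge0$, each $k$-subset of $A$ that misses exactly
$j$ colours has at most $2n^{1-j/(6k)}$ common neighbours.
\end{description}
\end{theorem}

\section{Polynomials on a Cross-Polytope}\label{sec:tools}

Fix a real $\lambda\ge1$ and an odd prime $\Delta$. Let $h$ be the least
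positive integer with $2^{h-2}\ge600\lambda\cdot384h^3$, and put
\[
m=2^{h-2},\qquad \Lambda=384h^3,\qquad \tau=\frac1{32h}.
\]
These numbers depend only on $\lambda$, and they satisfy
\begin{equation}\label{eq:m}
m\ge600\lambda\Lambda,\qquad m\Lambda=O(\lambda\log^6(2\lambda)).
\end{equation}
Next put
\[
K=m\Delta,\qquad d=32K^2\Delta,\qquad D=\binom{d+h}{h},\qquad w=d/\tau,\qquad R=4hw.
\]
Let $q>2R$ be a prime, and let $\cP$ be the $D$-dimensional space of polynomials
of degree at most $d$ in $h$ variables over $\F_q$. We evaluate polynomials at
integer points by reducing modulo $q$.

The elements of $\Z_\Delta^h$ are called \emph{positions}. A \emph{direction} is
a vector $v\in\{\pm1\}^h$ with $v_1=1$. It is a \emph{left} direction if
$v_2=1$ and a \emph{right} direction otherwise. By a \emph{hyperplane} we always
mean a set $\{p\in\Z_\Delta^h:\langle v,p\rangle=c\}$ where $v$ is a direction.
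There are $K$ left hyperplanes and $K$ right hyperplanes.

\begin{lemma}\label{lem:three}
Two non-parallel hyperplanes share exactly $\Delta^{h-2}$ positions. Three
distinct hyperplanes share at most $\Delta^{h-3}$.
\end{lemma}
\begin{proof}
It suffices to show that three distinct directions $u,v,v'$ are linearly
independent modulo $\Delta$. Suppose that $au+bv+cv'=0$. The first coordinate
gives $a+b+c=0$. In some coordinate one of the vectors, say $u$, differs from
the other two, and this gives $a=b+c$. As $\Delta$ is odd, $a=0$. Then
$b(v-v')=0$, so $b=c=0$.
\end{proof}

Let $\Omega=\{x\in\Z^h:\|x\|_1\le R\}$. For a set $P$ of positions, let
$\Omega_P$ consist of the points of $\Omega$ that reduce into $P$ modulo
$\Delta$, and write $\Omega_p=\Omega_{\{p\}}$. For a hyperplane $H$ and $p\in H$
define
\[
V_H=\{f|_{\Omega_H}:f\in\cP\},\qquad Z_p=\{\phi\in V_H:\phi|_{\Omega_p}=0\}.
\]
If $H$ is given by $\langle v,p\rangle=c$, then $\Omega_H$ is the union of the
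\emph{slices} $\{x\in\Omega:\langle v,x\rangle=j\}$ with $|j|\le R$ and
$j\equiv c\pmod\Delta$.

\begin{lemma}\label{lem:dim}
\textup{(a)} Every hyperplane $H$ has $\dim V_H\le\Lambda D/\Delta$.

\textup{(b)} If $P$ is a set of $z\Delta^h$ positions, then at most $q^{(1-z)D}$
polynomials in $\cP$ vanish on $\Omega_P$.
\end{lemma}
\begin{proof}
There are at most $3R/\Delta$ slices in $\Omega_H$. The restrictions to one
slice form a space of dimension at most $\binom{d+h-1}{h-1}\le hD/d$. Since
$3Rh/d=\Lambda$, part (a) follows.

For (b), consider the $D$ points $x\in\Z_{\ge0}^h$ with $\sum x_i\le d$.
Evaluations at these points are linearly independent on $\cP$, because their
matrix in the basis $\prod_i\binom{X_i}{\nu_i}$ is unitriangular. The same is
true of any translate of this set. Translate it by a uniformly random vector in
$\{0,\dots,\Delta-1\}^h$. The translate lies in $\Omega$, and on average $zD$ of
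its points lie in $\Omega_P$. So vanishing on $\Omega_P$ imposes at least $zD$
independent conditions.
\end{proof}

For the rest of this section we fix a hyperplane $H$, and $p$ is uniformly
random in $H$. The next lemma says that the spaces $Z_p$ form a subspace design.
The shape of $\Omega$ matters here: every slice, including the outermost ones,
contains a large box.

\begin{lemma}\label{lem:design}
Every subspace $W\subset V_H$ with $\dim W\le K$ satisfies
$\E_p\dim(W\cap Z_p)\le\tau\dim W$.
\end{lemma}
\begin{proof}
Put $g=h-1$. We treat a box, then one slice, and then all of $\Omega_H$.

\emph{A box.} Let $U$ be a space of polynomials of degree at most $d$ in
$Y_1,\dots,Y_g$, with $1\le e=\dim U\le K$. For $z\in\Z_\Delta^g$, let $U_z$ be
the subspace vanishing at all integer points $y\in[0,2w)^g$ with $y\equiv z$.
We claim that
\begin{equation}\label{eq:box}
\E_z\dim U_z\le\tau e.
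\end{equation}

Choose a basis $f_1,\dots,f_e$ of monic polynomials with distinct
lexicographically leading monomials $Y^{\mu_1},\dots,Y^{\mu_e}$. Let $\nabla_i$
be the forward difference operator with step $\Delta$ in $Y_i$. For
$\nu\in\Z_{\ge0}^g$, write $\nabla^\nu=\prod_i\nabla_i^{\nu_i}$ and
$(\mu)_\nu=\prod_i\mu_i(\mu_i-1)\cdots(\mu_i-\nu_i+1)$. Every exponent occurring
in $\nabla^\nu f_a$ is at most $\mu_a-\nu$ in the lexicographic order on $\Z^g$,
and the coefficient of $Y^{\mu_a-\nu}$ is $\Delta^{|\nu|}(\mu_a)_\nu$.

The functions $\mu\mapsto(\mu)_\nu$ with $\nu\in\{0,\dots,e-1\}^g$ span the
polynomials of degree less than $e$ in each variable. Such polynomials take
arbitrary values at the $e$ distinct points $\mu_a\in\F_q^g$. So there are
$\nu_1,\dots,\nu_e$ in this range with $\det((\mu_a)_{\nu_b})\ne0$. The polynomial
\[
\Phi=\det\bigl(\nabla^{\nu_b}f_a\bigr)_{a,b\in[e]}
\]
has degree at most $ed$. It is nonzero, since its coefficient at the exponent
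$\sum\mu_a-\sum\nu_b$ is a power of $\Delta$ times $\det((\mu_a)_{\nu_b})$.

Let $y\in[0,w)^g$ be an integer point with $y\equiv z$. As $K\Delta\le w$, each
$f\in U_z$ satisfies $\nabla^{\nu_b}f(y)=0$ for all $b$. A change of basis of
$U$ multiplies $\Phi$ by a nonzero constant, and after a suitable one,
$\dim U_z$ rows of the matrix vanish at $y$. Hence $\Phi$ vanishes at $y$ with
multiplicity at least $\dim U_z$. Since $\Delta$ divides $w$,
Lemma~\ref{lem:sz} gives $\E_z\dim U_z\le ed/w=\tau e$, which is~\eqref{eq:box}.

\emph{One slice.} After changing the signs of some coordinates, we may assume
that the slice is given by $\sum x_i=j$ with $0\le j\le R$. Let
$\iota(y)=(y,\,j-\sum y_i)$. For $y\in[0,2w)^g$ we have
$\|\iota(y)\|_1=\max(j,\,2\sum y_i-j)\le R$, so $\iota$ maps the box into the
slice. Modulo $\Delta$ it is a bijection from $\Z_\Delta^g$ to $H$. The
restriction of $f\in\cP$ to the slice determines, and is determined by, the
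polynomial $f\circ\iota$. So by~\eqref{eq:box}, in any space of $e\le K$
dimensions of restrictions to the slice, the subspace vanishing on the part of
the slice in $\Omega_p$ has average dimension at most $\tau e$.

\emph{All slices.} Order the slices. Let $W^i$ consist of the elements of $W$
that vanish on the first $i-1$ slices, and let $U^i$ be the restriction of $W^i$
to the $i$th slice. Then $\dim W=\sum_i\dim U^i$. In the same way,
$\dim(W\cap Z_p)$ is the sum over $i$ of the dimensions of the restrictions of
$W^i\cap Z_p$ to the $i$th slice. By the previous paragraph, the $i$th term has
average at most $\tau\dim U^i$.
\end{proof}

We say that $\phi,\phi'\in V_H$ \emph{collide at $p$} if $\phi\ne\phi'$ and
$\phi-\phi'\in Z_p$. By Lemma~\ref{lem:design}, a fixed pair collides with
probability at most $\tau$. The following extension to larger sets is
known~\cite{CDKSY,BCDZ}; we include the short proof.

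\begin{lemma}\label{lem:entropy}
Let $X\subset V_H$ with $1\le|X|\le K$. The expected fraction of the elements of
$X$ that collide at $p$ with another element of $X$ is at most $\tau\log|X|$.
\end{lemma}
\begin{proof}
Let $\dim W\le K$, and let $\ell$ be a real function on the subspaces of $W$.
Assume that $\ell(0)=0$, that $\ell$ attains its maximum at $W$, and that $\ell$
is supermodular:
$\ell(U)+\ell(U')\le\ell(U\cap U')+\ell(U+U')$. We show by induction on $\dim W$
that
\begin{equation}\label{eq:bl}
\E_p\,\ell(W\cap Z_p)\le\tau\,\ell(W).
\end{equation}
For $W\ne0$, let $\beta\ge0$ be the minimum of
$(\ell(W)-\ell(U))/(\dim W-\dim U)$ over proper subspaces, and let $U$ attain
it. The function $\ell'=\ell-\beta\dim$ is supermodular, and it attains its
maximum at both $W$ and $U$. Hence every subspace $Z\subset W$ satisfies
\[
\ell'(Z)\le\ell'(Z\cap U)+\ell'(Z+U)-\ell'(U)\le\ell'(Z\cap U).
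\]
Applying induction to $\ell'$ on $U$, and Lemma~\ref{lem:design} to $W$, we get
\[
\E_p\,\ell(W\cap Z_p)\le\E_p\,\ell'(U\cap Z_p)+\beta\tau\dim W
\le\tau\ell'(U)+\beta\tau\dim W=\tau\ell(W).
\]

Now translate $X$ so that it contains $0$, let $W$ be its span, and let $\xi$ be
uniform on $X$. Take $\ell(U)=\Ent(\xi\mid\xi\bmod U)$, the conditional entropy
in bits. This is supermodular by the submodularity of entropy, and
$\ell(W)=\log|X|$. Every element of $X$ that collides at $p$ with another
contributes at least $1/|X|$ to $\ell(W\cap Z_p)$. So~\eqref{eq:bl} proves the
lemma.
\end{proof}

Lemma~\ref{lem:entropy} says nothing once $|X|\ge2^{1/\tau}$. Larger sets can
indeed have many collisions, but only if their rank is very small.

\begin{theorem}\label{thm:growth}
Let $S\subset V_H$ with $1\le|S|\le K$. Suppose that each element of $S$
collides at $p$ with another element of $S$ with probability at least $1/2$.
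Then $\rk S\le|S|/(32m\Lambda)$.
\end{theorem}
\begin{proof}
Let $W$ be the span of the differences of elements of $S$, and put $t=16h$.
Choose $p_1,\dots,p_t\in H$ independently and uniformly, and let
$W_i=\sum_{j\le i}(W\cap Z_{p_j})$. By Lemma~\ref{lem:design},
\begin{equation}\label{eq:half}
\E\dim W_t\le t\tau\dim W=\tfrac12\dim W.
\end{equation}

Fix $\phi\in S$ and let $X_i=S\cap(\phi+W_i)$, so that $X_0=\{\phi\}$. Condition
on $p_1,\dots,p_i$, and suppose that $|X_i|\le2^{t/2}$. Then
$\tau\log|X_i|\le1/4$. Let $\eta$ be the fraction of the elements of $X_i$ that
collide at $p_{i+1}$ with some element of $S$, but with no element of $X_i$. The
hypothesis and Lemma~\ref{lem:entropy} give $\E\eta\ge1/4$.

These $\eta|X_i|$ elements lie in distinct cosets of $Z_{p_{i+1}}$. So their
partners are distinct elements of $X_{i+1}\setminus X_i$, and
$|X_{i+1}|\ge(1+\eta)|X_i|$. Since $1/(1+\eta)\le1-\eta/2$ on $[0,1]$, the
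conditional expectation of $1/|X_{i+1}|$ is at most $(7/8)/|X_i|$.

Let $\zeta_i=1/|X_i|$ if $|X_i|\le2^{t/2}$, and $\zeta_i=0$ otherwise. The sets
$X_i$ increase, so we have shown that $\E\zeta_{i+1}\le\frac78\E\zeta_i$.
Therefore
\[
\E\frac1{|X_t|}\le(7/8)^t+2^{-t/2}\le2(7/8)^t.
\]
Summing over $\phi\in S$, the number $N$ of cosets of $W_t$ that meet $S$
satisfies $\E N\le2(7/8)^t|S|$. We always have $\dim W\le\dim W_t+N-1$. Taking
expectations and using~\eqref{eq:half} gives
\[
\rk S=\dim W+1\le2\,\E N\le4(7/8)^{16h}|S|\le4\cdot8^{-h}|S|.
\]
Finally, $128m\Lambda\le m^2\le8^h$ by~\eqref{eq:m}.
\end{proof}

\section{Constructions of the Panchromatic Graphs}\label{sec:cons}

We keep the notation of Section~\ref{sec:tools}. Given $n$, let $q$ be the least
prime exceeding both $n^{16K/D}$ and a sufficiently large $q_0$. The $o(1)$ terms
below tend to zero as $q\to\infty$, uniformly in $n$ and at an explicit rate, so
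a suitable $q_0$ can be computed from $\lambda$ and $\Delta$.

A \emph{candidate} is a pair $(H,\phi)$ with $H$ a hyperplane and $\phi\in V_H$.
Its colour is $H$, and its \emph{atoms} are the $\Delta^{h-1}$ pairs
$(p,\phi|_{\Omega_p})$ with $p\in H$. The atoms of a set of candidates are the
atoms of its members. By Lemma~\ref{lem:dim} and Bertrand's postulate, the number
of candidates is at most
\begin{equation}\label{eq:size}
2Kq^{\Lambda D/\Delta}=O_K(n^{16m\Lambda}).
\end{equation}
We make the following random choices, all independently.
\begin{enumerate}
\item Each candidate receives at most one label, and it receives any given label
in $[n]$ with probability $\pi=q^{-D/(8K)}$. The labelled candidates are the
\emph{vertices}. A candidate is a vertex with probability
$n\pi\le q^{-D/(16K)}$.
\item Each ordered pair of atoms of candidates is declared \emph{open} with
probability $\theta$, where $\theta^{\Delta^{2h}}=q^{-D/4}$.
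\end{enumerate}
This takes time polynomial in~\eqref{eq:size}, up to a factor $O_K(1)$ and an
error of $o(1)$ in total variation from rounding the probabilities. Let $A$ be
the set of vertices whose colour is a left hyperplane, and let $B$ be the set of
the remaining vertices.

For $S\subset V_H$ write $S_p=\{\phi|_{\Omega_p}:\phi\in S\}$. Call the vertex
set \emph{expanding} if every set $S$ of at most $K$ vertices of a single colour
$H$ satisfies $\E_{p\in H}|S_p|\ge|S|/2$.

\begin{lemma}\label{lem:expand}
The vertex set is expanding with probability $1-o(1)$.
\end{lemma}
\begin{proof}
Fix $H$ and $u\le K$, and put $\rho=\lfloor u/(32m\Lambda)\rfloor$. A $u$-subset
of $V_H$ of rank at most $\rho$ is specified by $\rho$ points of $V_H$ and $u$
points in their affine hull. So there are at most
\[
q^{\rho\Lambda D/\Delta+\rho u}\le q^{uD/(32K)+uK}
\]
such sets. Each consists of vertices with probability at most $q^{-uD/(16K)}$.
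Since $D\ge d\ge96K^2$, the expected number that do is $o(1)$. So with
probability $1-o(1)$, every nonempty set $S$ of at most $K$ vertices of one
colour has $\rk S>|S|/(32m\Lambda)$.

Assume this, and suppose that $S$ is a minimal set violating expansion. Let
$\phi\in S$. The difference $|S_p|-|(S\setminus\{\phi\})_p|$ is the indicator
that $\phi$ collides at $p$ with no element of $S$. By minimality, its
expectation is less than $|S|/2-(|S|-1)/2=1/2$. So Theorem~\ref{thm:growth}
applies to $S$, and contradicts the lower bound on $\rk S$.
\end{proof}

\begin{lemma}\label{lem:few}
Suppose that the vertex set is expanding. If a set $S$ of at most $K$ vertices
uses at most $\lceil\Delta/4\rceil$ colours, then it has at least
$|S|\Delta^{h-1}/4$ atoms.
\end{lemma}
\begin{proof}
Suppose that the colour $H$ is used $u$ times. These $u$ vertices have at least
$u\Delta^{h-1}/2$ atoms, and at most $u$ at each position. Fewer than $\Delta/4$
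other colours are used, and they cover at most $\Delta^{h-1}/4$ positions of
$H$. So at least $u\Delta^{h-1}/4$ of these atoms are at positions lying in no
other used colour. Now sum over $H$.
\end{proof}

A polynomial $f\in\cP$ gives $2K$ candidates $(H,f|_{\Omega_H})$. The $K$
candidates on either side have exactly $\Delta^h$ atoms, namely the pairs
$(p,f|_{\Omega_p})$.

\begin{lemma}\label{lem:complete}
With probability $1-o(1)$, the following holds for every assignment $(x_H)$ of
labels to the $2K$ hyperplanes. There is an $f\in\cP$ such that each
$(H,f|_{\Omega_H})$ has label $x_H$, and all $\Delta^{2h}$ ordered pairs of
atoms $(p,f|_{\Omega_p})$ are open.
\end{lemma}
\begin{proof}
Fix $(x_H)$ and let $I_f$ be the event that $f$ works. We apply
Lemma~\ref{lem:janson}. The basic events say that a given candidate $(H,\phi)$
has label $x_H$, or that a given pair of atoms is open. We have
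$\pr(I_f)=\pi^{2K}\theta^{\Delta^{2h}}=q^{-D/2}$, so $\mu^2=q^D$.

Given $f$ and $g$, let $P$ be the set of positions $p$ such that $f-g$ vanishes
on $\Omega_p$, and write $|P|=z\Delta^h$. The events $I_f$ and $I_g$ share a
label event only for hyperplanes contained in $P$. There are at most $z\Delta$
of these in each direction, and so at most $2Kz$ in all. They also share
$|P|^2\le z\Delta^{2h}$ pairs of atoms. Hence
$\pr(I_f\cap I_g)\le q^{-D+zD/2}$, and nothing is shared if $P$ is empty.

By Lemma~\ref{lem:dim}(b), at most $q^D\cdot q^{(1-z)D}$ pairs $(f,g)$ give the
set $P$. Therefore
\[
\frac{\sigma}{\mu^2}\le\sum_{P\ne\emptyset}q^{-|P|D/(2\Delta^h)}
\le2^{\Delta^h}q^{-D/(2\Delta^h)}.
\]
So the probability that no $f$ works is exponentially small in a positive power
of $q$. A union bound over the $n^{2K}\le q^{D/8}$ assignments finishes the proof.
\end{proof}

We can now build the doubly panchromatic graphs.

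\begin{proof}[Proof of Theorem~\ref{thm:double}]
Take $\lambda=k/r$. If $k<m$, output a disjoint union of $n^{2k}$ copies of
$K_{k,k}$, one for each pair of words. This meets the time bound,
by~\eqref{eq:m}. Otherwise choose an odd prime $\Delta$ with
$k\le K=m\Delta\le3k$. Then
\begin{equation}\label{eq:r}
r/\Delta\ge m/(3\lambda)\ge200\Lambda.
\end{equation}
Join $(H,\phi)\in A$ to $(H',\phi')\in B$ if
\begin{enumerate}
\item[(i)] $\phi$ and $\phi'$ agree on $\Omega_{H\cap H'}$, and
\item[(ii)] $(\alpha,\alpha')$ is open for every atom $\alpha$ of $(H,\phi)$ and
every atom $\alpha'$ of $(H',\phi')$.
\end{enumerate}
We show that this graph is $(n,K,r)$-doubly panchromatic with probability
$1-o(1)$. Deleting $K-k$ colours from each side then gives the required graph,
and the time bound follows from~\eqref{eq:m} and~\eqref{eq:size}.

Completeness is Lemma~\ref{lem:complete}. For soundness it suffices, as $r\ge2$,
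to consider bicliques $(S,S')$ with $|S|=|S'|=r$. Put
$\kappa=\lceil\Delta/4\rceil$.

First suppose that one side, say $S$, uses $\kappa$ distinct colours
$H_1,\dots,H_\kappa$. Let $(H,\phi)$ and $(H,\phi')$ belong to $S'$. By (i),
$\phi-\phi'\in Z_p$ for every $p\in H\cap(H_1\cup\dots\cup H_\kappa)$. No $H_i$
is parallel to $H$. So by Lemma~\ref{lem:three}, the fraction of $H$ formed by
these positions is at least
\[
\frac\kappa\Delta-\binom\kappa2\frac1{\Delta^2}
=\frac\kappa\Delta\Bigl(1-\frac{\kappa-1}{2\Delta}\Bigr)\ge\frac7{32}>\tau.
\]
Lemma~\ref{lem:design} now forces $\phi=\phi'$. Thus $S'$ is rainbow. It then
uses $r\ge\kappa$ colours, and the same argument shows that $S$ is rainbow.

It remains to exclude bicliques in which both sides use fewer than $\kappa$
colours. Condition on an expanding vertex set, which does not affect the open
pairs. For such $S$ and $S'$, Lemma~\ref{lem:few} shows that (ii) requires at
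least $r^2\Delta^{2h-2}/16$ distinct pairs of atoms to be open. This has
probability at most $q^{-r^2D/(64\Delta^2)}$. So the expected number of such
bicliques is at most
\[
\bigl(Kq^{\Lambda D/\Delta}\bigr)^{2r}q^{-r^2D/(64\Delta^2)}
\le K^{2r}q^{-r\Lambda D/\Delta}=o(1),
\]
where we used~\eqref{eq:r}.
\end{proof}

For the one-sided construction we need a finer count of atoms.

\begin{lemma}\label{lem:atoms}
Suppose that the vertex set is expanding. If a $K$-set $S\subset A$ misses
exactly $\delta K$ of the $K$ left colours, then it has at least
$(1+\delta/6)\Delta^h$ atoms.
\end{lemma}
\begin{proof}
If $S$ uses fewer than $6\Delta$ colours, then its $\lceil\Delta/4\rceil$ most
frequent colours account for at least $K/24$ vertices. By Lemma~\ref{lem:few},
there are at least $m\Delta^h/96\ge2\Delta^h$ atoms. So assume that
$m(1-\delta)\ge6$. Let $p$ be a uniformly random position, and let $X(p)$ be the
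number of atoms of $S$ at $p$.

The number of used colours through $p$ is a sum of $m$ pairwise independent
indicators, one for each left direction. Its mean is $m(1-\delta)$, and by
concavity its variance is at most $m\delta(1-\delta)$. Chebyshev's inequality gives
\[
\pr(X=0)\le\frac{\delta}{m(1-\delta)}\le\frac\delta6.
\]

If a colour $H$ is used $u\ge1$ times, then $\E_{p\in H}(X(p)-1)\ge(u-1)/3$.
This is trivial for $u=1$. For $u=2,3$ it holds because a pair collides with
probability at most $\tau\le1/3$, and for $u\ge4$ it follows from expansion.
The numbers $u-1$ sum to $\delta K$ over the used colours. Every position lies
in the same number of left hyperplanes, so averaging over all $K$ of them gives
$\E\max(X-1,0)\ge\delta/3$. Hence
\[
\E X=1-\pr(X=0)+\E\max(X-1,0)\ge1+\delta/6.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Take $\lambda=1$ and let $m_0=m$, so that $k=K$. Sample $A$ as above, and assume
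the conclusions of Lemmas~\ref{lem:expand} and~\ref{lem:complete}. Replace $B$
by a set of $n^2$ new vertices. Each $b\in B$ marks each atom independently with
probability $n^{-1/\Delta^h}$, and is joined to $a\in A$ if it marks all atoms
of $a$.

A set with $g$ atoms has a binomially distributed number of common neighbours,
with mean $n^{2-g/\Delta^h}$. By Lemma~\ref{lem:complete}, every word is spelled
by a set for which the mean is $n$. By Lemma~\ref{lem:atoms}, the mean is at
most $n^{1-j/(6k)}$ for a $k$-set missing $j$ colours. These bounds are all at
least $n^{5/6}$. So by Chernoff's inequality, each required estimate fails with
probability at most $\exp(-n^{5/6}/8)$. There are only $O_k(n^{O(k)})$ sets to
consider, and a union bound applies for $n\ge n_0(k)$.
\end{proof}

\section{Conditional Time Lower Bounds}\label{sec:lower}

Each reduction below composes one of our graphs with a coloured instance, as in
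the framework of~\cite{BKN}.

\subsection{From Clique to Biclique}

\begin{theorem}\label{thm:exact}
There are an absolute constant $C$ and a randomized $O_k(n^C)$-time reduction
from $k$-\Clique{} to $k$-\Biclique. Consequently, under Hypothesis~\ref{hyp},
neither $k$-\Biclique{} nor $k$-\SetInt{} has a randomized
$O(n^{\gamma k/(2C)})$-time algorithm when $k$ is large.
\end{theorem}
\begin{proof}
Let $\Gamma$ be a graph on $[n]$, and sample an $(n,k,k)$-doubly panchromatic
graph. Consider an edge whose ends have colours $i,j$ and labels $x,y$. Keep it
if $i=j$ and $x=y$, or if $i\ne j$ and $xy\in E(\Gamma)$. Delete all other edges.

If $x_1,\dots,x_k$ is a clique in $\Gamma$, then a biclique with both sides
spelling $(x_1,\dots,x_k)$ survives. Conversely, a surviving $K_{k,k}$ is
rainbow on both sides, so its sides spell words $x$ and $y$. The edges with
$i=j$ show that $x=y$, and the other edges show that $x$ is a clique. For the
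last claim, note that solving $k$-\SetInt{} exactly decides $k$-\Biclique.
\end{proof}

In the other direction, $k$-\Biclique{} reduces to $2k$-\Clique. Take $k$ copies
of each side, and join vertices in different copies if they are distinct
vertices of the same side or adjacent vertices of opposite sides.

\subsection{Hardness of Approximating Biclique}

\begin{theorem}\label{thm:gap}
For all $g,\ell\ge1$ and $k=g\ell$, there is a randomized reduction that runs in
time $O_k(n^{O(g\log^7(2g))})$ and maps an instance of gap $\ell$-\Clique{} to a
bipartite graph such that the following hold with probability at least $0.99$.
\begin{description}
\item[Completeness] If the instance has an $\ell$-clique, then the graph
contains $K_{k,k}$.
\item[Soundness] If the instance has no clique on more than $\ell/3$ vertices,
then the graph contains no $K_{k/g,k/g}$.
\end{description}
\end{theorem}
\begin{proof}
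We use a standard disperser. Put $c=\lceil2\log g\rceil+5$. There are sets
$I_1,\dots,I_k\subset[\ell]$ of size at most $c$, any $\ell$ of which cover more
than $2\ell/3$ elements. Indeed, if each set consists of $c$ independent uniform
samples, then this fails with probability at most
\[
\binom{g\ell}{\ell}2^\ell(2/3)^{c\ell}\le\bigl(2eg(2/3)^c\bigr)^\ell<1.
\]
We find such sets by exhaustive search.

Let $\Gamma$ be the input graph on $[n]$. Sample an $(n^c,k,\ell)$-doubly
panchromatic graph, and read the label of a vertex of colour $i$ as a map
$I_i\to[n]$, in such a way that every map occurs. Consider an edge whose ends
carry $x\colon I_i\to[n]$ and $y\colon I_j\to[n]$. Keep it if, for all
$\alpha\in I_i$ and $\beta\in I_j$, the vertices $x(\alpha)$ and $y(\beta)$ are
equal when $\alpha=\beta$ and adjacent in $\Gamma$ when $\alpha\ne\beta$.

An $\ell$-clique is a map $[\ell]\to[n]$, and its restrictions to the sets $I_i$
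label a surviving $K_{k,k}$. Conversely, a surviving $K_{\ell,\ell}$ is rainbow
on both sides, so each side covers more than $2\ell/3$ elements of $[\ell]$.
More than $\ell/3$ elements $\alpha$ are therefore covered by both sides. For
such an $\alpha$, all labels in the biclique that are defined at $\alpha$ take a
common value $z_\alpha$. The vertices $z_\alpha$ are pairwise adjacent in $\Gamma$.
\end{proof}

\begin{corollary}\label{cor:approx}
\textup{(a)} For every fixed $g$, distinguishing bipartite graphs that contain
$K_{k,k}$ from those with no $K_{k/g,k/g}$ is \Wone-hard under randomized
fixed-parameter reductions.

\textup{(b)} Under Hypothesis~\ref{hyp}, no randomized $O_k(n^{O(1)})$-time
algorithm finds a $K_{s,s}$ with $s\ge k^{5/6}$ in every bipartite graph that
contains $K_{k,k}$.
\end{corollary}
\begin{proof}
Part (a) follows from Theorems~\ref{thm:lin} and~\ref{thm:gap}. For (b), take
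$b$ large and compose Theorem~\ref{thm:note} with Theorem~\ref{thm:gap}, using
$\ell=3(b^4+1)$ and $g=\lceil b^{0.9}\rceil$. Then $k=O(b^{4.9})$, so
$k^{5/6}\ge k/g$. The supposed algorithm therefore decides $M$-\Clique{} in time
$O_b(n^{O(Mg\log^7(2g)/b)})$. For large $b$ the exponent is less than $\gamma M$.
\end{proof}

\subsection{Hardness of Approximating Set Intersection}

\begin{theorem}\label{thm:xor}
There are an absolute constant $C$ and a randomized $O_k(n^C)$-time reduction
that maps an instance of $k$-\XOR{} to an instance of $K$-\SetInt{} with
$K\le Ck$, such that the following hold with probability at least $0.9$.
\begin{description}
\item[Completeness] If the input has a solution, then some $K$ left vertices
have at least $n^2/2$ common neighbours.
\item[Soundness] Otherwise, any $K$ left vertices have at most
$8n^{2-1/(12K)}$ common neighbours.
\end{description}
\end{theorem}
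\begin{proof}
We may assume that $n$ is large in terms of $k$. Choose an odd prime $\Delta$
with $k\le K=m_0\Delta\le3\max(k,m_0)$, and add $K-k$ lists of zero vectors. Let
$v_{i,x}$ be the $x$th vector of list $i$, and let $G(A,B)$ be the graph from
Theorem~\ref{thm:single}.

We create a gap by hashing, as in~\cite{KLM}. Let $Q=2^s$ satisfy
$n^{1/(12K)}/2<Q\le n^{1/(12K)}$, and choose independent uniformly random linear
maps $\psi_1,\dots,\psi_n\colon\F_2^L\to\F_2^s$. By Chernoff's inequality and a
union bound, with probability $1-o(1)$ every nonzero sum $\sum_iv_{i,x_i}$ lies
in the kernel of at most $2n/Q$ of the maps. Let
\[
U=\Bigl\{(t,y_1,\dots,y_K)\in[n]\times(\F_2^s)^K:\ \textstyle\sum_iy_i=0\Bigr\},
\]
so that $|U|\le n^2$. The output has left side $A$ and right side $U\times B$. A
vertex $a$ of colour $i$ and label $x$ is joined to $((t,y),b)$ if
$y_i=\psi_t(v_{i,x})$ and $ab\in E(G)$. The common neighbourhood of a set is then
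the product of a subset of $U$ and a subset of $B$.

If $x$ is a solution, take a set that spells $x$ and has at least $n/2$ common
neighbours in $G$. Its two factors have sizes $n$ and at least $n/2$.

Now suppose that there is no solution. For a rainbow $K$-set, the factors have
sizes at most $2n/Q$ and $2n$. For a $K$-set missing $j\ge1$ colours, they have
sizes at most $nQ^{j-1}$ and $2n^{1-j/(6K)}\le2nQ^{-2j}$. In both cases the
product is at most $4n^2/Q\le8n^{2-1/(12K)}$.
\end{proof}

The output has $N=O_k(n^C)$ vertices, so for large $n$ the gap is at least
$N^{c/K}$, with $c>0$ absolute.

To compare this with~\cite{BKN}, recall the usual reduction from a 3-CNF formula
with $\nu$ clauses to $k$-\XOR{} with $n=2^{O(\nu/k)}$. Split the clauses evenly
into $k$ groups, and let list $i$ have one vector for each satisfying assignment
of group $i$. There is one coordinate for each variable and each pair of groups
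containing it. Those two lists record the value of the variable there, and the
others record $0$. Hence Theorem~\ref{thm:xor} implies the \ETH{} lower bound
of~\cite{BKN}, with $N^{c/K}$ in place of $F(K)$.

\section{Open Problems}\label{sec:open}

\subsection*{Larger Gaps for Biclique}
Approximating $k$-\Clique{} within $k^{1-\varepsilon}$ is
\Wone-hard~\cite{CLZ26}. Is the same true of $k$-\Biclique? A doubly
panchromatic graph needs $n^{2k/r}$ vertices because it realizes every pair of
words. One could hope for smaller graphs that realize only the words of a given
linear code.

\subsection*{Set Intersection from Clique}
Theorem~\ref{thm:xor} starts from $k$-\XOR. Is there a reduction from
$k$-\Clique{} to approximating $O(k)$-\SetInt{} within a factor of $2$?

\subsection*{Derandomization}
Explicit doubly panchromatic graphs would make Theorems~\ref{thm:exact}
and~\ref{thm:gap} deterministic. It would also be interesting to remove the
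logarithms from the exponent in Theorem~\ref{thm:double}.

\end{document}
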